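\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Vanishing orders of $p$-harmonic functions near $p=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in high dimensions, for every $p\neq2$ close to $2$, the vanishing order of a $p$-harmonic function may fail to exist, takes a continuum of values, and is not upper semicontinuous. A single function with polynomial boundary values has all these properties: on its critical set it realizes every decay profile whose logarithmic slope stays in a certain interval. The growth of entire solutions can be prescribed in the same way. The proof reduces the blow-up process to a flow on harmonic polynomials and constructs a horseshoe for this flow.
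\end{abstract}

\maketitle

\section{Introduction}
We study the behavior near critical points of weak solutions of
\begin{equation}\label{eq-p}
\dv(|Du|^{p-2}Du)=0\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $1<p<\infty$. The \emph{vanishing order} of $u$ at $x$ is
\[
\ord(u,x)=\lim_{r\to0}\frac{\log\sup_{B_r(x)}|u-u(x)|}{\log r},
\]
provided that the limit exists. The corresponding lower and upper limits are the \emph{lower} and \emph{upper orders}. For a nonconstant harmonic function the order exists, is an integer, and is upper semicontinuous in $x$. The same holds for linear equations with Lipschitz coefficients, where a frequency function is available \cite{GL}. These facts underlie the stratification of nodal and critical sets, and they raise the following question.

\begin{question}\label{question}
Let $p\neq2$, and consider points at which a solution of \eqref{eq-p} has finite upper order. Does the vanishing order exist? Do its possible values form a discrete, or at least countable, set? Is it upper semicontinuous?
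\end{question}

In the plane all three answers are affirmative. The hodograph representations of Iwaniec--Manfredi \cite{IM} and Aronsson \cite{Ar89} show that the order at a critical point is the degree of one of a sequence of homogeneous solutions; see also \cite{Ar86}.

For $n\geq3$ much less is known. Finiteness of the order was proved for axially symmetric solutions in \cite{Ax}, where a sequence of homogeneous solutions is also constructed. Other homogeneous examples are due to Arroyo--Calder--Parviainen \cite{ACP} and Kauranen--Siltakoski \cite{KS}. A nonlinear frequency function was studied by Granlund--Marola \cite{GM}. Lower bounds for the order at a critical point follow from the gradient estimates of Lee--Lee \cite{LL}, Oh \cite{Oh}, and Lee--Oh \cite{LO}. None of these works decides Question~\ref{question} for general solutions, and we know of no answer in the literature.

Our main theorem shows that all three answers are negative.

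\begin{theorem}[Prescribed decay]\label{thm-main}
There is $n_0$ such that for every $n\geq n_0$ one can find a harmonic polynomial $h$ on $\R^n$, an integer $k\geq2$, and numbers $g_0<g_1$ and $\eps_0>0$ with the following property. Let $0<|p-2|<\eps_0$, set
\[
J_p=\{k-(p-2)g:\ g_0\leq g\leq g_1\},
\]
and let $U$ be the $p$-harmonic function in $B_3$ with boundary values $h$. Then for every Lipschitz function $\varphi:(-\infty,0]\to\R$ with $\varphi(0)=0$ and $\varphi'\in J_p$ a.e., there is a point $x_\varphi\in\partial B_1$ such that
\begin{equation}\label{eq-main}
C^{-1}e^{\varphi(\log r)}\leq\sup_{B_r(x_\varphi)}|U|\leq Ce^{\varphi(\log r)}\quad\text{for }0<r\leq1.
\end{equation}
The constant $C$ depends only on $n$ and $p$.
\end{theorem}

\begin{corollary}\label{cor}
The function $U$ has the following properties.
\begin{enumerate}[(i)]
\item For all $\lambda\leq\lambda'$ in $J_p$, some point has lower order $\lambda$ and upper order $\lambda'$. Thus the order need not exist, and every number in $J_p$ occurs as an order.
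\item For all $\lambda,\lambda'\in J_p$, there are points $x_i\to x$ in $\partial B_1$ with $\ord(U,x_i)=\lambda'$ and $\ord(U,x)=\lambda$.
\end{enumerate}
\end{corollary}

The second theorem is the counterpart at infinity. It shows that the growth rates of entire solutions are not quantized either.

\begin{theorem}[Prescribed growth]\label{thm-entire}
Let $n$ and $p$ be as in Theorem~\ref{thm-main}. For every Lipschitz function $\varphi:\R\to\R$ with $\varphi'\in J_p$ a.e., there is a $p$-harmonic function $u$ on $\R^n$ such that
\[
C^{-1}e^{\varphi(\log r)}\leq\sup_{B_r}|u|\leq Ce^{\varphi(\log r)}\quad\text{for all }r>0.
\]
\end{theorem}

By Corollary~\ref{cor}, the critical set of $U$ cannot be divided into countably many strata of constant order. We note the limits of these results. The dimension $n_0$ is large and not explicit, and $p$ is close to $2$. The orders in $J_p$ are finite, so the unique continuation problem is left open. We also make no claim about the degrees of exactly homogeneous solutions.

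The proof has four steps.

\medskip
\noindent\textit{Step 1: Compactness.} We work in a symmetry class whose polynomials of lowest degree are $P_a=\sum_{j=1}^ma_jP_j$. With $\eps=p-2$ and $t=-\log r$, the coefficients of a solution obey $a'\approx\eps F(a)$. The field $F$ comes from the term $Du\log|Du|$ in the expansion of the flux at $p=2$. This combination of harmonic compactness and first variation was used for quadratic profiles in \cite{LL}. We need it in all degrees and for differences of solutions, and for this we add a cone inequality of the kind used for inertial manifolds \cite{MS}.

\medskip
\noindent\textit{Step 2: First variation.} We build the $P_j$ from complex monomials containing many auxiliary variables. By the law of large numbers, $F$ is then close to an explicit integral against Gamma distributions.

\medskip
\noindent\textit{Step 3: Horseshoe.} These integrals approximate the equations of a recurrent neural network, which can reproduce arbitrary dynamics, as in \cite{FN}. See \cite{Po} for the realization of vector fields in parabolic equations. We obtain a horseshoe whose two symbols produce different rates of decay.

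\medskip
\noindent\textit{Step 4: Iteration.} Every sequence of symbols is followed at some critical point of $U$, by an inverse shadowing argument in the spirit of \cite{CP}. A distortion estimate lets us choose the symbols so as to track $\varphi$.

\medskip
Section~\ref{sec-pre} fixes the symmetry class and the notation. The four steps occupy Sections~\ref{sec-comp}--\ref{sec-proof}. The asymptotic computation needed in Step~3 is given in Appendix~\ref{sec-app}.

\section{Preliminaries}\label{sec-pre}
We write $\eps=p-2$ and $\|\cdot\|=\|\cdot\|_{L^2(B_1)}$. The interior estimates of \cite{DB,To} are uniform for $|\eps|\leq1/2$; see \cite[Lemmas~2.5 and~2.8]{DP}. Thus, for some $\alpha_0=\alpha_0(n)>0$, every $p$-harmonic function in $B_1$ satisfies
\begin{equation}\label{eq-int}
\|u\|_{C^{1,\alpha_0}(B_R)}\leq C(n,R)\|u\|\quad\text{for }R<1.
\end{equation}
In particular, a sequence of solutions that is bounded in $L^2$, with $\eps\to0$, subconverges in $C^1_{\rm loc}$ to a harmonic function.

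Write $x=(Z,x')\in\C^d\times\R^{n-2d}$. A \emph{configuration} consists of a finite set $\mathcal A$ of multi-indices on $\C^d$, all of length $k$, and a group of permutations of the coordinates that preserves $\mathcal A$. We require each $\alpha\in\mathcal A$ to have a \emph{private coordinate}, in which $\alpha$ is positive and all other members of $\mathcal A$ vanish. If $\mathcal A_1,\dots,\mathcal A_m$ are the orbits, we set
\[
P_j=\re\ |\mathcal A_j|^{-1/2}\sum_{\alpha\in\mathcal A_j}\frac{Z^\alpha}{\sqrt{\alpha!}},\qquad P_a=\sum_{j=1}^ma_jP_j .
\]
The $P_j$ are harmonic, mutually orthogonal on spheres, and of equal norm. A real function $u$ is \emph{symmetric} if it is invariant under the group and under $Z\mapsto\overline Z$, and if
\[
u(e^{i\vartheta_1}Z_1,\dots,e^{i\vartheta_d}Z_d,x')=\pm u(Z,x')
\]
whenever $e^{i\alpha\cdot\vartheta}=\pm1$ for all $\alpha\in\mathcal A$, with the same sign throughout. By uniqueness, symmetric data on a sphere centered at $0$ have symmetric harmonic and $p$-harmonic extensions.

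\begin{lemma}\label{lem-sym}
The symmetric polynomials of degree at most $k$ are the $P_a$.
\end{lemma}

\begin{proof}
Suppose that $Z^\mu\overline Z{}^\nu(x')^\kappa$ occurs in such a polynomial. The character $\mu-\nu$ is trivial on the common kernel of the characters in $\mathcal A$, so $\mu-\nu=\sum n_\alpha\alpha$ with $n_\alpha\in\Z$. Taking all $\vartheta_A=\pi/k$ shows that $\sum n_\alpha$ is odd. Since $|\mu|-|\nu|=k\sum n_\alpha$, the degree bound forces, up to conjugation, $\nu=0$, $\kappa=0$, and $\sum n_\alpha=1$. The private coordinates give $n_\alpha\geq0$, so $\mu\in\mathcal A$. The remaining symmetries make the coefficients real and constant on orbits.
\end{proof}

Fix a radial $0\leq\eta\in C_c^\infty(B_{1/2})$ with $\int P_j^2\eta=1$. For symmetric $w$, define
\[
w^t(x)=e^{kt}w(e^{-t}x),\qquad a_w(t)=\Big(\int w^tP_j\eta\Big)_{j=1}^m,\qquad\varrho_w(t)=\|w^t-P_{a_w(t)}\|.
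\]
A symmetric $p$-harmonic function $u$ in $B_1$ is \emph{admissible} if $a_u(0)\neq0$ and $\varrho_u(0)\leq|a_u(0)|$.

The function $\Psi_j=-P_j\int_{|x|}^\infty s\eta(s)\,ds$ satisfies $\Delta\Psi_j=P_j((n+2k)\eta+|x|\eta')$. Differentiating $a_w$ and integrating by parts, we get
\begin{equation}\label{eq-der}
a_w'(0)_j=-\int Dw\cdot D\Psi_j .
\end{equation}
If $w$ is $p$-harmonic, the right-hand side equals $\int(|Dw|^\eps-1)Dw\cdot D\Psi_j$. We therefore define
\begin{equation}\label{eq-F}
F_j(a)=\int G(DP_a)\cdot D\Psi_j,\qquad G(\xi)=\xi\log|\xi|.
\end{equation}

We will use the following local bound for nonuniformly elliptic equations.

\begin{thmletter}[\cite{Tr}; see also {\cite[Theorem~1]{BS}}]\label{thm-Tr}
Let $\mathbf A$ be a field of positive definite symmetric matrices with $\mathbf A,\mathbf A^{-1}\in L^{2n}(B_{3/4})$. If $w\in C^1(\overline B_{3/4})$ solves $\dv(\mathbf ADw)=0$ weakly, then $\sup_{B_{5/8}}|w|\leq C\|w\|_{L^2(B_{3/4})}$, where $C$ depends only on $n$ and the two $L^{2n}$ norms.
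\end{thmletter}

\section{Compactness}\label{sec-comp}
In this section the configuration and $n$ are fixed, constants may depend on them, and $|\eps|$ is sufficiently small.

\begin{lemma}\label{lem-neg}
There are $\sigma,C>0$ such that $\int_{B_{3/4}}|Du|^{-\sigma}\leq C$ for every admissible $u$ with $|a_u(0)|=1$. This includes the case $\eps=0$.
\end{lemma}

\begin{proof}
Put $H(x,r)=\fint_{B_r(x)}|Du|^2$. Limits of such functions $u$ as $\eps\to0$ are nonconstant and harmonic. Hence $H(x,1/16)\geq c>0$ and $H(x,1/8)\leq KH(x,1/16)$ for $x\in B_{13/16}$. We may take $K$ to be an odd power of $2$.

We propagate this inequality by a familiar compactness argument; compare \cite{LS}. We claim that for any nonconstant $p$-harmonic function in $B_1$,
\[
H(0,1)\leq KH(0,1/2)\quad\Longrightarrow\quad H(0,1/2)\leq KH(0,1/4).
\]
Otherwise, normalize $H(0,1)=1$, subtract constants, and let $\eps\to0$. The harmonic limit satisfies $H(0,1)\leq1\leq KH(0,1/2)$ and $H(0,1/2)\geq KH(0,1/4)$. For this limit, $H(0,r)=\sum_{i\geq0}c_ir^{2i}$ with $c_i\geq0$ not all zero, and
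\[
\sum_ic_i(1-K4^{-i})^2=H(0,1)-2KH(0,1/2)+K^2H(0,1/4)\leq0.
\]
This is impossible because $K\neq4^i$.

By iteration, $|Du|^2dx$ is doubling on all small balls centered in $B_{13/16}$. Together with \eqref{eq-int} and Poincar\'e's inequality, this gives $\sup_Q|Du|^2\leq C\fint_Q|Du|^2$ for all small cubes $Q\subset B_{13/16}$. A weight satisfying a reverse H\"older inequality belongs to a Muckenhoupt class \cite{CF}. Thus $\fint_Q|Du|^{-\sigma}\leq C(\fint_Q|Du|^2)^{-\sigma/2}$ for some $\sigma>0$. Covering $B_{3/4}$ by cubes of a fixed size finishes the proof.
\end{proof}

Applied to $P_a$, the lemma shows that $\log|DP_a|$ depends continuously on $a\neq0$ in $L^1(B_{1/2})$. Hence $F$ is $C^1$ on $\R^m\setminus\{0\}$, and \eqref{eq-F} may be differentiated under the integral.

Fix $T$ with $2^{k+1+n/2}e^{-T}\leq1/8$, and set $\mathcal D_w=\varrho_w-|\eps|^{1/4}|a_w|$.

\begin{lemma}\label{lem-step}
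Let $u$ be admissible, let $v$ be admissible or zero, and put $w=u-v$. Then
\begin{align}
\|Dw\|_{L^{3/2}(B_{1/2})}&\leq C\|w\|,\label{eq-grad}\\
|a_w(s)-a_w(0)|&\leq C|\eps|^{1/2}\|w\|&&\text{for }0\leq s\leq2T,\label{eq-slow}\\
\mathcal D_w(s)&\leq\tfrac12\mathcal D_w(0)&&\text{for }T\leq s\leq2T.\label{eq-cone}
\end{align}
\end{lemma}

\begin{proof}
By homogeneity and symmetry, assume $|a_v(0)|\leq|a_u(0)|=1$. Then $Du$ and $Dv$ are uniformly bounded in $B_{3/4}$. We have $\dv(\mathbf ADw)=0$, where $\mathbf A$ is the average of
\[
|\xi|^\eps\Big(I+\eps\frac{\xi\otimes\xi}{|\xi|^2}\Big)
\]
over the segment from $Dv$ to $Du$. For $0<\tau<1/2$, the average of $|\xi|^{-\tau}$ over this segment is at most $C|Du|^{-\tau}$. Hence, if $|\eps|\leq\tau/2$,
\[
|\mathbf A-I|\leq C_\tau|\eps||Du|^{-\tau}\quad\text{and}\quad|\mathbf A^{-1}|\leq C|Du|^{-\tau}.
\]
Taking $\tau$ small and using Lemma~\ref{lem-neg}, we obtain
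\begin{equation}\label{eq-A}
\|\mathbf A-I\|_{L^{2n}(B_{3/4})}\leq C|\eps|,\qquad\|\mathbf A^{-1}\|_{L^{2n}(B_{3/4})}\leq C.
\end{equation}
Theorem~\ref{thm-Tr} gives $\sup_{B_{5/8}}|w|\leq C\|w\|$. Caccioppoli's inequality then gives $\int_{B_{1/2}}\mathbf ADw\cdot Dw\leq C\|w\|^2$, and \eqref{eq-grad} follows from H\"older's inequality.

Let $f$ be the harmonic replacement of $w$ in $B_{1/2}$. Since $\Delta(w-f)=\dv((I-\mathbf A)Dw)$, duality yields $\|w-f\|_{L^1(B_{1/2})}\leq C|\eps|\|w\|$. Both functions are bounded by $C\|w\|$, so
\[
\|w-f\|_{L^2(B_{1/2})}\leq C|\eps|^{1/2}\|w\|.
\]
As $a_f$ is constant, this proves \eqref{eq-slow}. By Lemma~\ref{lem-sym}, the expansion of $f-P_{a_f}$ contains only degrees greater than $k$. The choice of $T$ therefore gives $\varrho_f(s)\leq\frac18\|f-P_{a_f}\|_{L^2(B_{1/2})}$ for $s\geq T$. Consequently,
\[
\varrho_w(s)\leq\tfrac18\varrho_w(0)+C|\eps|^{1/2}\|w\|\quad\text{for }T\leq s\leq2T.
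\]
Combining this with \eqref{eq-slow} and $\|w\|\leq\varrho_w(0)+C|a_w(0)|$ proves \eqref{eq-cone}.
\end{proof}

Taking $v=0$ and iterating, we see that $u^t$ is admissible for all $t\geq T$, and that
\begin{equation}\label{eq-amp}
\big|\log|a_u(t)|-\log|a_u(t')|\big|\leq C|\eps|^{1/2}(1+|t-t'|)\quad\text{for }t,t'\geq0.
\end{equation}
For $\eps\neq0$, define
\[
\hat a_u=\frac{a_u}{|a_u|},\qquad\mathcal R_u=\frac{a_u'}{\eps|a_u|}-F(\hat a_u).
\]

\begin{proposition}[Reduction]\label{prop-red}
For every $\vartheta>0$ there are $\eps_1,\tau_0>0$ such that, if $0<|\eps|<\eps_1$, the functions $u,v$ are admissible, and $\tau=\min\{t,t'\}\geq\tau_0$, then
\begin{gather}
|\mathcal R_u(t)|\leq\vartheta,\label{eq-C0}\\
|\mathcal R_u(t)-\mathcal R_v(t')|\leq\vartheta|\hat a_u(t)-\hat a_v(t')|+C_\eps e^{-\tau/(2T)}.\label{eq-Lip}
\end{gather}
\end{proposition}

\begin{proof}
Put $\tilde u=u^t/|a_u(t)|$, $\tilde v=v^{t'}/|a_v(t')|$, $w=\tilde u-\tilde v$, and $c=a_w(0)=\hat a_u(t)-\hat a_v(t')$. With $j=\lfloor\tau/T\rfloor-1$, iterate \eqref{eq-cone} from time $-jT$. By \eqref{eq-amp}, we have $\varrho_w(-jT)\leq C\exp(C|\eps|^{1/2}j)$. Hence
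\begin{equation}\label{eq-slaved}
\varrho_w(0)\leq|\eps|^{1/4}|c|+Ce^{-\tau/(2T)}.
\end{equation}
In the same way, $\varrho_{\tilde u}(0)$ and $\varrho_{\tilde v}(0)$ are at most $|\eps|^{1/4}+Ce^{-\tau/(2T)}$.

Consider any sequence with $\eps\to0$ and $\tau\to\infty$. Along a subsequence, $\tilde u\to P_a$ in $C^1_{\rm loc}(B_1)$, with $|a|=1$. Since $(|\xi|^\eps-1)\xi/\eps\to G(\xi)$ locally uniformly, \eqref{eq-der} gives $\mathcal R_u(t)\to0$. This proves \eqref{eq-C0}.

Suppose that the last term in \eqref{eq-slaved} is the larger one. Then $\|w\|\leq C_\eps e^{-\tau/(2T)}$, and \eqref{eq-Lip} follows from \eqref{eq-der}, \eqref{eq-grad}, and the Lipschitz continuity of $F$ on the unit sphere. It thus suffices to show that $|\mathcal R_u(t)-\mathcal R_v(t')|=o(|c|)$ along sequences as above with $c\neq0$ and $\varrho_w(0)\leq2|\eps|^{1/4}|c|$.

If $c$ stays away from zero, this follows from the previous paragraph. Otherwise, we may assume that $\tilde v\to P_a$ as well and that $c/|c|\to e$. Then $w/|c|\to P_e$ in $L^2(B_1)$, so $Dw/|c|\rightharpoonup DP_e$ in $L^{3/2}(B_{1/2})$ by \eqref{eq-grad}. Moreover, $(\mathbf A-I)/\eps\to DG(DP_a)$ almost everywhere, and hence in $L^3(B_{1/2})$ by \eqref{eq-A}. It follows that
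\[
\frac{a_w'(0)_j}{\eps|c|}=\int\frac{\mathbf A-I}{\eps}\frac{Dw}{|c|}\cdot D\Psi_j\longrightarrow DF_j(a)e.
\]
The quotient $(F_j(\hat a_u(t))-F_j(\hat a_v(t')))/|c|$ has the same limit, as required.
\end{proof}

\section{First variation}\label{sec-var}
Let $\Delta=\{b\in(0,1)^m:\sum b_j=1\}$ and $\one=(1,\dots,1)$. We identify a unit vector $a$ with positive entries with the point $b=(a_j^2)\in\Delta$, and write $R^F_j(b)=F_j(a)/a_j$.

Regularizing the logarithm as in \cite[Lemma~5.1]{LL}, one finds that
\[
\dv G(DP_a)=\mathcal N_a:=\frac{D^2P_a(DP_a,DP_a)}{|DP_a|^2}
\]
in distributions. Since $\mathcal N_aP_j$ is homogeneous and independent of $x'$, we obtain
\begin{equation}\label{eq-gauss}
F_j(a)=c_*\,\E[\mathcal N_aP_j].
\end{equation}
Here $c_*>0$ does not depend on $a$ or $j$, and the coordinates of $Z$ are independent complex Gaussians with $\E|Z_A|^2=1$.

Let $\Gamma=(\Gamma_1,\dots,\Gamma_m)$ be orbits of multi-indices under one permutation group of finitely many variables $s_A$. We always assume that all entries of these multi-indices are at least $3$. Their lengths may differ. Define
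\begin{equation}\label{eq-RG}
w_j(s)=\frac1{|\Gamma_j|}\sum_{\gamma\in\Gamma_j}\frac{s^\gamma}{\gamma!},\qquad W=\sum_jb_jw_j,\qquad R^\Gamma_j(b)=\sum_A\E\big[s_A\,\partial_Aw_j\,\partial_A\log W\big],
\end{equation}
where the $s_A$ are independent exponential variables of mean one.

\begin{proposition}\label{prop-model}
For every $\Gamma$ there is a sequence of configurations with $R^F/c_*\to R^\Gamma$ in $C^1_{\rm loc}(\Delta)$.
\end{proposition}

\begin{proof}
Let $\gamma$ range over the disjoint union of the $\Gamma_j$. For large $k$ and $N$, take $Z=(z,y)$, with one complex variable $z_A$ for each $s_A$ and further variables $y_{\gamma,i}$, $1\leq i\leq N$. The monomials $z^\gamma y_{\gamma,i}^{k-|\gamma|}$ form a configuration with $m$ orbits under the product of the given group and $S_N$. For this configuration, $P_a=\re f$, where
\[
f=\sum_\gamma Q_\gamma(z)g_\gamma(y),\qquad Q_\gamma=\frac{a_jz^\gamma}{\sqrt{|\Gamma_j|\gamma!}}\ \ (\gamma\in\Gamma_j),\qquad g_\gamma=\sum_{i=1}^N\frac{y_{\gamma,i}^{k-|\gamma|}}{\sqrt{N(k-|\gamma|)!}}.
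\]
With $s_A=|z_A|^2$ we have $\sum|Q_\gamma|^2=W$.

Put $h_\gamma=k^{-1}\sum_i|\partial_ig_\gamma|^2$ and $e_\gamma=\sum_i\partial_i^2g_\gamma\,(\overline{\partial_ig_\gamma})^2$, and let $N\to\infty$ with $k$ fixed. Then $e_\gamma\to0$ and $h_\gamma\to1-|\gamma|/k$ in every $L^q$, and the moments of $g_\gamma$ tend to those of a standard complex Gaussian. Each negative moment of $h_\gamma$ stays bounded by the arithmetic--geometric mean inequality. We can therefore choose $N=N(k)$ so that, as $k\to\infty$,
\begin{equation}\label{eq-lln}
h_\gamma^{\pm1}\to1,\qquad e_\gamma\to0,\qquad g_\gamma=O(1)\qquad\text{in every }L^q,\ q<\infty.
\end{equation}

Subscripts $A,B$ will denote holomorphic derivatives in $z$. Since $DP_a$ is the conjugate of the holomorphic gradient of $f$, we have $\mathcal N_a=\re\mathsf N/\mathsf D$, where
\begin{align*}
\mathsf D&=\frac1W\sum_\gamma|Q_\gamma|^2h_\gamma+\frac1{kW}\sum_A|f_A|^2,\\
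\mathsf N&=\frac2W\sum_{A,\gamma}\overline{f_A}\,(Q_\gamma)_A\overline{Q_\gamma}\,h_\gamma+\frac1{kW}\Big(\sum_\gamma Q_\gamma\overline{Q_\gamma}{}^2e_\gamma+\sum_{A,B}f_{AB}\overline{f_A}\,\overline{f_B}\Big).
\end{align*}
Let $\mathsf N_0=2\sum_A\overline{f_A}\,W_A/W$ and $\varpi=1+\sum_A|z_A|^{-1}$, and restrict $b$ to a compact subset of $\Delta$. A $z$-derivative of $Q_\gamma$ of order $i$ is $O(\varpi^i\sqrt W)$. Hence
\[
\mathsf D-1=o(1)\varpi^2,\qquad\mathsf N-\mathsf N_0=o(1)\varpi^4\sqrt W,\qquad\mathsf N_0=O(1)\varpi^2\sqrt W.
\]
Here $o(1)$ and $O(1)$ are dominated by functions of $y$ alone that tend to zero, respectively stay bounded, in every $L^q$. The same bounds hold for the first derivatives in $a$. Since $\mathsf D\geq\min h_\gamma$, both $\mathcal N_a-\re\mathsf N_0$ and its $a$-derivatives are $o(1)\varpi^6\sqrt W$. Also $P_j=O(1)\sqrt W$, and $\E[\varpi^6W]<\infty$ because all exponents are at least $3$. Thus $\E[(\mathcal N_a-\re\mathsf N_0)P_j]\to0$ in $C^1_{\rm loc}$.

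Finally, the $g_\gamma$ are orthonormal and $\E[g_\gamma g_{\gamma'}]=0$. Integrating first in $y$ gives
\[
\E[P_j\re\mathsf N_0]=a_j\sum_A\E\big[\partial_{\bar z_A}w_j\,\partial_{z_A}\log W\big]=a_jR_j^\Gamma(b).
\]
The conclusion follows from \eqref{eq-gauss}.
\end{proof}

\section{Horseshoe}\label{sec-horse}
The next statement expresses the flexibility of \eqref{eq-RG}. It is proved in Appendix~\ref{sec-app}. Limits are taken in $C^1_{\rm loc}(\Delta)$, and $\log b=(\log b_j)_j$.

\begin{proposition}\label{prop-flex}
For every $m\geq2$ there is a convex cone $\mathcal C$ of smooth maps $\Delta\to\R^m$ with the following properties.
\begin{enumerate}[(i)]
\item Each member of $\mathcal C$ is a limit of maps $cR^\Gamma+c'\one$ with constants $c>0$ and $c'\in\R$.
\item For every matrix $B$, the map $Bb-\log b$ is a limit of maps $R+q\one$, where $R\in\mathcal C$ and $q$ is a smooth scalar function.
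\item For every $r\in\Z^m$, the map $(r\cdot b)^2\one$ is a limit of members of $\mathcal C$.
\end{enumerate}
\end{proposition}

We first describe a model system for $\xi\in\R^{m-2}$, using the maximum norm. Let $\Lambda=\operatorname{diag}(5,-5,-1,\dots,-1)$ and $\mathbf v=(1,1,0,\dots,0)$. Choose a smooth $\phi\geq0$ of integral one supported in $[-0.1,0.1]$. Choose also a smooth function $\mathsf H$ equal to $0$ on $(-\infty,0.1]$ and to $1$ on $[0.3,\infty)$. Set
\[
V(\theta,\xi)=\Lambda\xi+\mathsf H(\xi_2-\xi_1)\sum_{i\in\Z}\phi(\theta-i)\,\mathbf v.
\]
For $\omega\in\{0,1\}^\Z$, let $\xi^\omega$ be the bounded solution of $\xi'=\Lambda\xi+\sum_i\omega_i\phi(\theta-i)\mathbf v$. Then $|\xi^\omega|<1.3$ and
\[
\xi^\omega_2(\theta)-\xi^\omega_1(\theta)=\sum_i\omega_i\int e^{-5|\theta-s|}\phi(s-i)\,ds.
\]
For $|\theta-i|\leq0.1$, this quantity exceeds $0.36$ if $\omega_i=1$ and is less than $0.04$ if $\omega_i=0$. Therefore, on the \emph{tube} $\{|\xi-\xi^\omega(\theta)|\leq0.01\}$,
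\begin{equation}\label{eq-affine}
V(\theta,\xi)=\Lambda\xi+\sum_i\omega_i\phi(\theta-i)\,\mathbf v.
\end{equation}
On the same tube, for $|\theta-i|\leq1/2$, we also have
\begin{equation}\label{eq-sep}
\xi_2-\xi_1\leq0.022\ \text{ if }\omega_{i-1}=\omega_i=\omega_{i+1}=0,\qquad\xi_2-\xi_1\geq0.029\ \text{ if }\omega_i=1.
\end{equation}

A map $R:\Delta\to\R^m$ determines a \emph{growth rate} and a \emph{flow} by
\[
g=b\cdot R,\qquad\dot b_j=b_j(R_j-g).
\]
The flow does not change when a function times $\one$ is added to $R$. For $R=R^F$, we have $g=a\cdot F(a)$, and the flow is the projection of $\dot a=F(a)$ to the unit sphere, up to a factor $2$ in time. Fix $\delta=10^{-3}$.

\begin{proposition}[Horseshoe]\label{prop-horse}
There are a configuration and a compact set $\mathcal K\subset\Delta$, with smooth coordinates $(\theta,\xi)\in(\R/\Z)\times[-2,2]^{m-2}$, such that $R^F$ has the following properties.
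\begin{enumerate}[(i)]
\item On $\mathcal K$, the flow satisfies $\dot\theta>0$ and $d\xi/d\theta=V+E$, where $|E|<\delta$ and $|D_\xi E|<\delta$.
\item The sets $\mathcal K_0=\{\xi_2-\xi_1\leq0.022\}$ and $\mathcal K_1=\{\xi_2-\xi_1\geq0.029\}$ satisfy $\max_{\mathcal K_0}g<\min_{\mathcal K_1}g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $(\R/\Z)\times[-2,2]^2$ in $(0,1)^3$ by
\[
x=\tfrac12(1,1,1)+\tfrac1{20}\big((5+\xi_1+\xi_2)\cos2\pi\theta,\ (5+\xi_1+\xi_2)\sin2\pi\theta,\ \xi_2-\xi_1\big),
\]
and put $X_\nu=\log(x_\nu/(1-x_\nu))$. Choose a smooth $v:[0,1]^3\to\R^3$ such that, on the image, $\dot X=-X+v(x)$ is the system $\dot\theta=1$, $(\dot\xi_1,\dot\xi_2)=(V_1,V_2)$.

Let $L$ be large, let $m=(L+1)^3$, and index the coordinates of $b$ by $j\in\{0,\dots,L\}^3$. With $C_j=\prod_\nu\binom L{j_\nu}$, consider
\[
R_j(b)=-\log b_j+\log C_j+j\cdot\sum_ib_i\,v(i/L).
\]
Since $\sum b_i=1$, this map has the form $Bb-\log b$. Write uniquely $\log(b_j/C_j)=c+j\cdot X+Y_j$, where $Y$ lies in a fixed complement of the affine functions of $j$. In the coordinates $(X,Y)$ on $\Delta$, the flow is
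\[
\dot X=-X+\sum_ib_i\,v(i/L),\qquad\dot Y=-Y.
\]
When $Y=0$ we have $b_j=C_j\prod_\nu x_\nu^{j_\nu}(1-x_\nu)^{L-j_\nu}$. The sum above is then the Bernstein polynomial of $v$, which tends to $v$ in $C^1$ as $L\to\infty$. Fix $L$ large, and then let $(\xi_3,\dots,\xi_{m-2})$ be linear coordinates of $Y/\rho$ with $\rho>0$ small. This defines $\mathcal K$, and $R$ satisfies (i).

Both (i) and (ii) are open conditions in $C^1(\mathcal K)$. By Proposition~\ref{prop-flex}(ii), some $R^0\in\mathcal C$ satisfies (i). Take $r_j=j_3$. When $Y=0$ we have $r\cdot b=Lx_3$, so for small $\rho$,
\[
\max_{\mathcal K_0}(r\cdot b)^2<\min_{\mathcal K_1}(r\cdot b)^2.
\]
Hence $R^0+\tau(r\cdot b)^2\one$ satisfies (i) and (ii) for large $\tau$. By Proposition~\ref{prop-flex}(iii), so does a member of $\mathcal C$. The two conditions are invariant under $R\mapsto cR+c'\one$ with $c>0$. Proposition~\ref{prop-flex}(i) and Proposition~\ref{prop-model} now provide the configuration.
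\end{proof}

\section{Proof of the main theorems}\label{sec-proof}
Fix the configuration of Proposition~\ref{prop-horse}, let $n\geq n_0=2d+m$, and choose
\[
\max_{\mathcal K_0}g<g_0<g_1<\min_{\mathcal K_1}g,\qquad h(Z,x')=\sum_{j=1}^mx_j'P_j(Z).
\]
The polynomial $h$ is symmetric and harmonic. Let $U$ be its $p$-harmonic extension in $B_3$. By minimality, $U-h$ is bounded in $W_0^{1,3/2}(B_3)$ as $\eps\to0$. Every limit is harmonic, so $U\to h$ in $C^1_{\rm loc}(B_3)$.

For a unit vector $e\in\R^m$, let $x_e$ be the point with $Z=0$ and $x'=(e,0)$. The function $u_e=U(x_e+\cdot)$ is symmetric, and it tends to $P_e+h$ in $C^1(\overline B_1)$, uniformly in $e$. Since $h$ is homogeneous of degree $k+1$, there is $t_0$ such that $u_e^{t_0}$ is admissible for all $e$ and all small $|\eps|$. We write $a_e=a_{u_e}$. Both $a_e(t)$ and $a_e'(t)$ are continuous in $(e,t)$.

We assume $\eps>0$. If $\eps<0$, replace $\theta$ by $-\theta$ and reverse the sequences $\omega$. This reflects $\phi$ and changes the signs of $\Lambda$ and $\mathbf v$. The only property of $\Lambda$ used below is that it is diagonal with entries of modulus at least one. The proof then differs only in that the two symbols exchange roles in the last step.

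Apply Proposition~\ref{prop-red} with a small $\vartheta$, and put $t_1=t_0+\tau_0$. As long as $t\geq t_1$ and $\hat a_e(t)\in\mathcal K$, the coordinates of $\hat a_e$ satisfy $c\eps\leq d\theta/dt\leq C\eps$. We lift $\theta$ to $\R$ and use it as the independent variable. The derivatives of $\xi$, $\eps t$, and $\log|a_e|$ with respect to $\theta$ are smooth functions of $\hat a_e$ and $F(\hat a_e)+\mathcal R_{u_e}$. Thus, if $\vartheta$ is small enough,
\begin{equation}\label{eq-pseudo}
\frac{d\xi_e}{d\theta}=V(\theta,\xi_e)+E_e(\theta),\qquad|E_e|\leq2\delta.
\end{equation}

\begin{lemma}[Shadowing]\label{lem-shadow}
If $\eps$ is small, then for every $\omega\in\{0,1\}^\Z$ there is $e(\omega)$ whose trajectory reaches $\theta=0$ at a time in $[t_1,C_\eps]$ and stays in the tube of $\omega$ for all $\theta\geq0$.
\end{lemma}

\begin{proof}
A superscript $+$ will denote the components on which $\Lambda$ is positive. For $\zeta=\zeta^+$ with $|\zeta|\leq3\delta$, let $e$ have coordinates $(-\iota,\xi^\omega(0)+\zeta)$, where $\iota>0$ is small and fixed. As $\eps\to0$, we have $a_e(t_1)\to e$ uniformly. Hence the trajectory reaches $\theta=0$ at a time in $[t_1,C_\eps]$, and $y=\xi_e-\xi^\omega$ satisfies
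\[
y(0)=\zeta+y_0(\zeta),\qquad|y_0|\leq\delta,
\]
with $y_0$ continuous. By \eqref{eq-affine} and \eqref{eq-pseudo}, $y'=\Lambda y+E_e$ while $|y|\leq0.01$.

The pairs $(\zeta,\theta)$ for which $|y|\leq0.01$ on $[0,\theta]$ form a closed set on which $E_e(\theta)$ is continuous. By Tietze's theorem, it extends to a continuous function $\tilde E(\zeta,\theta)$ for all $\theta\geq0$, with $|\tilde E|\leq2\delta$. Brouwer's theorem gives a solution of
\[
\zeta=-y_0^+(\zeta)-\int_0^\infty e^{-\Lambda s}\tilde E^+(\zeta,s)\,ds,\qquad|\zeta|\leq3\delta.
\]
For this $\zeta$, the solution of $\tilde y'=\Lambda\tilde y+\tilde E$ with $\tilde y(0)=y(0)$ satisfies $|\tilde y|\leq3\delta$ on $[0,\infty)$. It agrees with $y$ while $|y|\leq0.01$, and hence for all $\theta\geq0$.
\end{proof}

Let $t_\omega(\theta)$ and $\ell_\omega(\theta)$ be the values of $t$ and $\log|a_{e(\omega)}|$ along this trajectory. By \eqref{eq-amp}, both are bounded by $C_\eps$ at $\theta=0$.

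\begin{lemma}[Bounded distortion]\label{lem-dist}
Let $N\geq0$ be an integer. If $\omega_i=\omega_i'$ for all $i\leq N$, then
\[
|t_\omega(N)-t_{\omega'}(N)|+|\ell_\omega(N)-\ell_{\omega'}(N)|\leq C_\eps,
\]
where $C_\eps$ is independent of $N$, $\omega$, and $\omega'$.
\end{lemma}

\begin{proof}
Let $e=e(\omega)$, $e'=e(\omega')$, and $y=\xi_e-\xi_{e'}$. Both times $t_\omega(\theta)-t_0$ and $t_{\omega'}(\theta)-t_0$ are at least $c\theta/\eps\geq2T\theta$. For small $\vartheta$, Propositions~\ref{prop-red} and~\ref{prop-horse} therefore give
\[
|E_e-E_{e'}|\leq2\delta|y|+C_\eps e^{-\theta},\qquad|t_\omega'-t_{\omega'}'|+|\ell_\omega'-\ell_{\omega'}'|\leq C_\eps(|y|+e^{-\theta}).
\]
By \eqref{eq-affine}, $y'=\Lambda y+E_e-E_{e'}$ on $[0,N]$. Integrate the contracting components from $0$ and the expanding ones from $N$. This gives
\[
|y(\theta)|\leq4(e^{-\theta}+e^{\theta-N})+\int_0^Ne^{-|\theta-s|}\big(2\delta|y(s)|+C_\eps e^{-s}\big)\,ds.
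\]
The weight $\varpi(\theta)=e^{-\theta/2}+e^{(\theta-N)/2}$ satisfies $\int e^{-|\theta-s|}\varpi(s)\,ds\leq4\varpi(\theta)$. Since $8\delta<1$, we obtain $|y|\leq C_\eps\varpi$. As $\int_0^N\varpi\leq4$, the lemma follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Set $\Phi_\omega=\ell_\omega-kt_\omega-\varphi(-t_\omega)$, and write $\varphi'(-t)=k-\eps\bar g(t)$ with $\bar g\in[g_0,g_1]$. By \eqref{eq-C0},
\[
\frac{d\Phi_\omega}{dt}=\eps\big(g-\bar g+O(\vartheta)\big).
\]
For small $\vartheta$, it follows that $d\Phi_\omega/d\theta$ is bounded, is at most $-c$ in $\mathcal K_0$, and is at least $c$ in $\mathcal K_1$. By \eqref{eq-sep}, there is an integer $N$ with the following property. If $\omega$ is constant on the block of indices $jN<i\leq(j+1)N$, then $\Phi_\omega((j+1)N)-\Phi_\omega(jN)$ is negative when the constant is $0$ and positive when it is $1$.

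We construct $\omega$ block by block, starting from $\omega_i=0$ for $i\leq0$. Suppose that it is defined for $i\leq jN$, and let $\omega^j$ be its extension by zeros. Fill the next block with $0$ if $\Phi_{\omega^j}(jN)\geq0$, and with $1$ otherwise. For the resulting sequence, Lemma~\ref{lem-dist} gives
\[
|\Phi_\omega(jN)-\Phi_{\omega^j}(jN)|\leq C_1\quad\text{for all }j.
\]
Thus $\Phi_\omega$ decreases over the next block whenever $\Phi_\omega(jN)>C_1$, and increases whenever $\Phi_\omega(jN)<-C_1$. Its initial value and its variation on each block are bounded. Hence $|\Phi_\omega|\leq C$ on $[0,\infty)$, with $C$ independent of $\varphi$.

Let $e=e(\omega)$ and $x_\varphi=x_e$. Admissibility, \eqref{eq-int}, and \eqref{eq-amp} show that $\sup_{B_1}|u_e^t|$ is comparable to $|a_e(t)|$ for $t\geq t_0+T+1$. The bound on $\Phi_\omega$ therefore gives \eqref{eq-main} for $r=e^{-t}\leq e^{-C_\eps}$. The remaining radii are covered by increasing $C$.
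\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), let $\varphi'$ alternate between $\lambda$ and $\lambda'$ on intervals of rapidly increasing length. For (ii), let $\varphi_i'=\lambda$ on $(-i,0)$ and $\varphi_i'=\lambda'$ on $(-\infty,-i)$. The points $x_{\varphi_i}$ have order $\lambda'$, and a subsequence converges to some $x\in\partial B_1$. Since $C$ in \eqref{eq-main} is independent of $i$, the quantity $\sup_{B_r(x)}|U|$ is comparable to $r^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-entire}]
Apply Theorem~\ref{thm-main} to $\varphi_i=\varphi(i+\cdot)-\varphi(i)$. The functions $e^{\varphi(i)}U(x_{\varphi_i}+e^{-i}x)$ are $p$-harmonic in $B_{e^i}$ and satisfy the required bounds for $r\leq e^i$. By \eqref{eq-int}, a subsequence converges in $C^1_{\rm loc}(\R^n)$, and its limit is the desired solution.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop-flex}}\label{sec-app}
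A \emph{factor} $(l,r,M)$, with $r\in\Z^m$ and $M\geq3$, consists of $M$ variables permuted by $S_M$. Its $j$th orbit has exponent $l+r_j$ on one variable and exponent $l$ on all the others. We use two kinds of factors:
\begin{itemize}
\item \emph{light}: $l\geq4\max|r_j|+3$, and we set $\sigma=1$;
\item \emph{heavy}: $l=3(q+1)$ and $r=-3q\,\mathbf e_i$ for an integer $q\geq2$, and we set $\sigma=1/q$.
\end{itemize}
Here $\mathbf e_i$ is the $i$th basis vector. In both cases all exponents are at least $3$.

Let $\langle\cdot\rangle$ denote integration against $s^le^{-s}\,ds/l!$. Define
\[
\chi_j(s)=\frac{l!\,s^{r_j}}{(l+r_j)!},\qquad d_j=l\langle\chi_j'\rangle=\frac{lr_j}{l+r_j},\qquad K_{ij}=\langle\chi_i\chi_j\rangle=\frac{l!\,(l+r_i+r_j)!}{(l+r_i)!\,(l+r_j)!}.
\]
To obtain convergence of derivatives, we allow complex weights $\beta$ in
\[
\Sigma=\Big\{\beta\in(\C\setminus\{0\})^m:\ \sum\beta_j=1,\ |\arg\beta_j|<\pi/4\Big\}.
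\]
Put $\chi_\beta=\sum\beta_j\chi_j$ and $\psi=\sum\beta_j(l\chi_j'-d_j\chi_j)$, so that $\langle\chi_\beta\rangle=1$ and $\langle\psi\rangle=0$. For independent $s_1,\dots,s_M$ with law $\langle\cdot\rangle$, define
\begin{equation}\label{eq-Theta}
\Theta_j^M(\beta)=\E\Big[\frac{\chi_j(s_1)}{S}\Big(r_j\chi_\beta'(s_1)+\sum_A\psi(s_A)\Big)\Big],\qquad S=\sum_A\chi_\beta(s_A).
\end{equation}

\begin{lemma}\label{lem-factor}
The holomorphic maps $M^\sigma\Theta^M$ are uniformly bounded on $\Sigma$ and converge locally uniformly as $M\to\infty$. On $\Delta$, the limit for a light factor is
\begin{equation}\label{eq-light}
\Theta_j(\beta)=\sum_i\frac{K_{ij}\,r_jr_i^2\,\beta_i}{(l+r_i)(l+r_i+r_j)}+\sum_{i,i'}\frac{K_{ii'}\,l\,r_ir_{i'}\,\beta_i\beta_{i'}}{(l+r_i)(l+r_i+r_{i'})}.
\end{equation}
For a heavy factor it is
\begin{equation}\label{eq-heavy}
\Theta_j(\beta)=c_q\big(-\delta_{ij}\beta_i^{1/q}+(q+1)\beta_i^{1+1/q}\big),\qquad c_q>0.
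\end{equation}
\end{lemma}

\begin{proof}
By Vitali's theorem, it suffices to prove the bound on $\Sigma$ and pointwise convergence on $\Delta$. Let $S_1=S-\chi_\beta(s_1)$. By symmetry and $\langle\psi\rangle=0$,
\begin{equation}\label{eq-Theta2}
\Theta_j^M=\E\Big[\frac{\big(\chi_j(r_j\chi_\beta'+\psi)\big)(s_1)}{S}\Big]-(M-1)\,\E\Big[\frac{\chi_j(s_2)}{S_1}\,\frac{(\psi\chi_\beta)(s_1)}{S}\Big].
\end{equation}
Put $Y=\sum_{A\geq3}\min_j\chi_j(s_A)$. Taking real parts gives $|S_1|\geq Y$ and $|S|\geq c(|\beta_i|\chi_i(s_1)+Y)$ for every $i$. Jensen's inequality gives $\E(M/Y)^4\leq C$, which supplies the uniform integrability needed below. Also, $S/M\to1$ and $S_1/M\to1$ almost surely.

For a light factor, the numerators in \eqref{eq-Theta2} are integrable. Hence $M\Theta^M_j$ is bounded and tends to $\langle\chi_j(r_j\chi_\beta'+\psi)\rangle-\langle\psi\chi_\beta\rangle$. The identity $\langle\chi_j\chi_i'\rangle=r_iK_{ij}/(l+r_i+r_j)$ turns this into \eqref{eq-light}.

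For a heavy factor, write $\chi=\chi_i=l!\,s^{-3q}/6$; the other $\chi_j$ equal one. With $\Upsilon=|\beta_i|\chi^2+\chi(1+1/s)$, we have
\[
\chi_j(r_j\chi_\beta'+\psi)=-9q\,\delta_{ij}\frac{\beta_i\chi^2}{s}+O(\Upsilon),\qquad-\psi\chi_\beta=9q(q+1)\beta_i\frac{\beta_i\chi^2}{s}+O(\Upsilon).
\]
Integration in $s_1$ gives
\begin{gather*}
\Big\langle\frac{|\beta_i|\chi^2}{s(|\beta_i|\chi+Y)}\Big\rangle\leq C\int_0^\infty s^2\min\Big\{1,\frac{s^{-3q}}Y\Big\}\,ds\leq CY^{-1/q},\\
\Big\langle\frac{\Upsilon}{|\beta_i|\chi+Y}\Big\rangle\leq C\big(Y^{-4/(3q)}+Y^{-1}\big).
\end{gather*}
This proves the uniform bound and shows that the $\Upsilon$ terms contribute $o(M^{-1/q})$. For real $\beta$, the substitution $s=(\beta_i/M)^{1/(3q)}x$ shows that, almost surely,
\[
M^{1/q}\Big\langle\frac{\beta_i\chi^2}{s(\chi_\beta+S_1)}\Big\rangle\longrightarrow\frac{\beta_i^{1/q}}6\int_0^\infty\frac{x^2\,dx}{1+6x^{3q}/l!}.
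\]
Inserting this into \eqref{eq-Theta2} proves \eqref{eq-heavy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-flex}]
Let $\mathcal C$ be the convex cone generated by all the maps \eqref{eq-light} and \eqref{eq-heavy}.

\smallskip
\noindent\textit{Proof of (i).} Consider a finite sum $\sum_\nu c_\nu\Theta^\nu$ with $c_\nu>0$. For small $\tau>0$, take the corresponding factors with $M_\nu=\lceil(c_\nu\tau)^{-1/\sigma_\nu}\rceil$. For each of them, add the $m-1$ factors obtained by cyclically shifting $r$, with $M=\lceil\tau^{-2/\sigma_\nu}\rceil$, and assign them $c_\nu=0$. The sum $\sum_\nu d^\nu$ over all factors is then a multiple of $\one$. Let $\Gamma_j$ be the product of the $j$th orbits of all factors.

Let $\E_j$ be the expectation in which $\gamma$ is uniform in $\Gamma_j$ and, given $\gamma$, the $s_A$ are independent with densities $s^{\gamma_A}e^{-s}/\gamma_A!$. Then \eqref{eq-RG} reads
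\[
R_j^\Gamma=\E_j\sum_A\gamma_A\,\partial_A\log W.
\]
Moreover,
\[
W=\Big(\prod_\nu\prod_{A\in\nu}\frac{s_A^{l_\nu}}{l_\nu!}\Big)\sum_ib_i\prod_\nu X_i^\nu,\qquad X_i^\nu=\frac1{M_\nu}\sum_{A\in\nu}\chi_i^\nu(s_A).
\]
Since $\E_j[\gamma_A/s_A]=1$, the first product contributes the constant $\sum M_\nu l_\nu$ to $R_j^\Gamma$. Define vectors $\pi$ and $\beta^\nu$, each with sum one, by
\[
\pi_i\propto b_i\prod_{\nu'}X_i^{\nu'},\qquad\beta_i^\nu\propto b_i\prod_{\nu'\neq\nu}X_i^{\nu'}.
\]
Condition on the variables outside the factor $\nu$, which fixes $\beta^\nu$. By \eqref{eq-Theta}, the remaining contribution of this factor to $R_j^\Gamma$ is $\E_j[\Theta_j^{\nu,M_\nu}(\beta^\nu)+d^\nu\cdot\pi]$. The terms $d^\nu\cdot\pi$ add up to a constant. Hence, for some $c'$ independent of $j$ and $b$,
\[
\frac{R_j^\Gamma(b)-c'}{\tau}=\sum_\nu\E_j\big[\tau^{-1}\Theta_j^{\nu,M_\nu}(\beta^\nu)\big].
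\]
For complex $b$ with $|\arg b_i|<\pi/8$ we have $\beta^\nu\in\Sigma$. By Lemma~\ref{lem-factor}, the right-hand side is holomorphic there and bounded uniformly in $\tau$. For $b\in\Delta$, the law of large numbers gives $\beta^\nu\to b$ in probability as $\tau\to0$, so the right-hand side tends to $\sum c_\nu\Theta_j^\nu(b)$. By Vitali's theorem, the convergence holds in $C^1_{\rm loc}(\Delta)$.

\smallskip
\noindent\textit{Proof of (ii).} We work modulo functions times $\one$, so the last terms in \eqref{eq-light} and \eqref{eq-heavy} can be dropped. Multiply \eqref{eq-light} by $l^2$ and let $l\to\infty$. Since $K_{ij}\to1$, we obtain the map $(\sum_ir_i^2b_i)\,r$, and replacing $r$ by $-r$ gives its negative. The choice $r=\mathbf e_j$ gives $b_j\mathbf e_j$. For $i\neq j$, the sum of the maps for $r=\mathbf e_j+\mathbf e_i$ and $r=\mathbf e_j-\mathbf e_i$ is $2(b_i+b_j)\mathbf e_j$. Thus we obtain all linear maps, including the constant maps on $\Delta$. From \eqref{eq-heavy} we then obtain $q(1-b_i^{1/q})\mathbf e_i$, which tends to $-(\log b_i)\mathbf e_i$ as $q\to\infty$.

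\smallskip
\noindent\textit{Proof of (iii).} Multiply \eqref{eq-light} by $l$ and let $l\to\infty$.
\end{proof}

\end{document}
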